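\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\X}{{\mathbb X}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
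\newcommand{\fd}{{\mathfrak d}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Der}{{\rm Der}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\slp}{{\rm sl}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\sm}{{\rm sm}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{0-cycles on rationally connected varieties over $\Q_p^{\nr}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic cycles, rationally connected varieties, Fargues--Fontaine curve}
\subjclass[2020]{Primary 14C25; Secondary 14M22, 14G20, 14G45}

\maketitle

\begin{quote}\emph{Abstract.}
We prove that the Chow group of 0-cycles of degree zero on a smooth projective
rationally connected variety over the maximal unramified extension of a $p$-adic
field is killed by a power of $p$. No condition is imposed on the reduction.
This settles the prime-to-$p$ part of a question of Colliot-Th\'el\`ene for
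these fields. The main tool is a freeness theorem for morphisms from the
Fargues--Fontaine curve.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
The goal of this paper is to compute, up to $p$-torsion, the Chow group of
0-cycles on a rationally connected variety over the maximal unramified extension
of a $p$-adic field. We allow arbitrary reduction, and we do not assume that the
variety has a regular model. The computation rests on a vanishing theorem for
fibrations over the line and on a positivity theorem for morphisms from the
Fargues--Fontaine curve. We begin by recalling the problem and stating these
results.

\subsection{The question of Colliot-Th\'el\`ene}
Let $X$ be a smooth projective rationally connected variety over a field of
characteristic zero, and let $A_0(X) \subset \CH_0(X)$ be the subgroup of classes
of degree zero. This group has finite exponent \cite[Proposition~11]{CT05}, and
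it vanishes over an algebraically closed field. Colliot-Th\'el\`ene
\cite[\S~11]{CT11} asked whether it also vanishes over $C_1$ fields. The basic
examples in characteristic zero are the function fields of complex curves, the
field $\C((t))$ and, by a theorem of Lang, the field $\Q_p^{\nr}$.

The first two cases were settled recently. Tian \cite{Tian} used the minimal
model program to reduce the case of $\C((t))$ to the integral Hodge conjecture
for 1-cycles on rationally connected varieties. This conjecture is now proven
(see \cite{HW}, \cite{IHC}). The case of function fields is deduced from the
results of \cite{HW} in \cite{Wu}. Tian and Xu \cite{TX} treat 1-cycles on
separably rationally connected varieties in positive characteristic.

Much less is known over $\Q_p^{\nr}$. Koll\'ar \cite{Kollar04} proved the
vanishing when $X$ has a smooth model with separably rationally connected special
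fiber. Esnault and Wittenberg \cite{EW} described $\CH_0(X)/\ell$, for
$\ell \neq p$, in terms of the special fiber of a regular model, and applied this
to surfaces. Esnault, Levine and Wittenberg \cite{ELW} showed that the index of
$X$ is a power of $p$. The methods of equal characteristic do not carry over, as
there is neither a global curve over the residue field nor a minimal model program
in all dimensions. Our main result is the following.

\begin{thm}\label{thm:Main}
Let $K$ be an algebraic extension of $\Q_p^{\nr}$ and let $X$ be a smooth
projective rationally connected variety over $K$. Then $A_0(X)$ is killed by a
power of $p$.
\end{thm}

This answers the question for these fields away from $p$, in every dimension.
We do not prove that the $p$-primary part vanishes in general
(see Remark~\ref{remk:p-part}).

\subsection{Fibrations over the line}
We deduce Theorem~\ref{thm:Main} from the following result. It says that, modulo
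$\ell$, a rational point of a rationally connected fibration can be moved into
any prescribed disc of the base.

\begin{thm}\label{thm:Fib}
Let $K$ be the maximal unramified extension of a $p$-adic field and let
$\ell \neq p$ be a prime. Let $W$ be a smooth projective variety over $K$ and let
$f: W \to \P^1$ be a surjective morphism with rationally connected general fibers.
Let $\chi: \CH_0(W) \to \Z/\ell$ be a homomorphism. Assume that for some $R > 0$,
it kills all closed points $x$ with $|f(x)| > R$. Then it kills every
$w \in W(K)$.
\end{thm}

\subsection{Free morphisms from the Fargues--Fontaine curve}
In characteristic zero, a rational curve through a very general point of a smooth
variety is free. We prove an analogue of this for the Fargues--Fontaine curve
$\X_C$ of a $p$-adic field and a complete algebraically closed field $C$ of
characteristic $p$ (see \S~\ref{sec:FF}).

\begin{thm}\label{thm:Free}
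Let $C_0 \subset C$ be an extension of such fields. Let $Z$ be a regular integral
scheme of finite type over $\X_{C_0}$ and let $z: \X_C \to Z$ be a dominant
morphism over $\X_{C_0}$. Then $z$ factors through the smooth locus of
$Z \to \X_{C_0}$, and all slopes of $z^*T_{Z/\X_{C_0}}$ are positive.
\end{thm}

\subsection{Applications}
Theorem~\ref{thm:Main} has the following consequences.

\begin{cor}\label{cor:Appl}
\leavevmode
\begin{enumerate}
\item
In the situation of Theorem~\ref{thm:Main}, the map
$\deg: \CH_0(X)[1/p] \to \Z[1/p]$ is an isomorphism.
\item
For every $d$, there is an integer $N(d) \ge 1$ such that $A_0(X) = 0$ for every
prime $p \nmid N(d)$ and every smooth Fano variety $X$ of dimension $d$ over an
algebraic extension of $\Q_p^{\nr}$.
\item
If $X$ is a smooth projective rationally connected variety over a $p$-adic field,
then every element of $A_0(X)$ of order prime to $p$ dies over a finite unramified
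extension.
\end{enumerate}
\end{cor}

\subsection{Outline of proofs}
In \S~\ref{sec:Char}, we represent a character of $\CH_0(W)$ by a vertical divisor
$D$ on a model of $W$. We follow Esnault and Wittenberg \cite{EW} here, and use
Gabber's alterations in place of a regular model. In \S~\ref{sec:Slope}, we
evaluate $D$ on a morphism $z: \X_C \to W$ along the family of Gauss valuations.
This gives a piecewise affine function whose slope is constant modulo $\ell$. The
resulting invariant $\slp(z)$ is locally constant in families.

We prove Theorem~\ref{thm:Fib} in \S~\ref{sec:Fib} by a continuity argument. We
start from a morphism $z$ with $\slp(z) = \chi(w)$ and deform it until $f(z)$ is
large. The set of parameters that we can reach is closed by compactness. For
openness, the usual method of attaching rational curves is of no use, because it
raises the degree at every step. Theorem~\ref{thm:Free} replaces it. It shows that
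$z$ is already free in a resolution of its own Zariski closure, where the Jacobian
criterion of Fargues and Scholze \cite{FS} applies.

Theorem~\ref{thm:Free} is proven in \S~\ref{sec:Free}. We produce vector fields
along $z$ from automorphisms of $C$. We then adapt Miyaoka's integrability
argument \cite{Miyaoka} and the slope method of Bost \cite{Bost} and
Bogomolov--McQuillan \cite{BM}. In \S~\ref{sec:Main}, we apply
Theorem~\ref{thm:Fib} to a Weil restriction along a pencil of finite algebras. The
idea of deforming a cover of the base to a more convenient one is due to Graber,
Harris and Starr \cite{GHS}.

\subsection{Notations}
We fix distinct primes $p$ and $\ell$. We let $E$ be a finite extension of $\Q_p$
with uniformizer $\pi$ and residue field $\F_q$. Until \S~\ref{sec:Main}, we let
$K$ be its maximal unramified extension and $k$ the residue field of $K$.
A variety is geometrically integral, and rational connectedness is understood
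geometrically.

A \emph{valued field over $K$} is an extension $H$ with a Krull valuation $v$
whose ring dominates $\sO_K$. Its value group is denoted by $\Gamma_v$. A finite
extension $L/K$ is totally ramified, and $v_L$ is its normalized valuation. For
$z \in W(L)$, we let $[z] \in \CH_0(W)$ be the push-forward of ${\rm Spec}(L)$.

A \emph{model} of $W$ is an integral projective flat $\sO_K$-scheme $\sW$ with
generic fiber $W$. A Cartier divisor $D$ on $\sW$ is \emph{vertical} if it is
supported on the special fiber. For a point $z \in W(H)$, we let
$v(z,D) \in \Gamma_v$ be the value at $z$ of a local equation of $D$ at the center
of $z$.

\section{Characters of the Chow group and vertical divisors}\label{sec:Char}
In this section, we describe the characters of order $\ell$ of the Chow group of
0-cycles in terms of models.

\subsection{Known results}
We shall use the following three theorems.

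\begin{thm}[Gabber, {\cite[Exp.~X, Theorem~2.4]{ILO}}]\label{thm:Gabber}
Let $\sW_0$ be an integral projective flat $\sO_K$-scheme. Then there is a
projective, surjective and generically finite morphism $\sW' \to \sW_0$ of degree
prime to $\ell$ such that $\sW'$ is integral and regular, and its reduced special
fiber is a strict normal crossing divisor.
\end{thm}

\begin{thm}[Saito--Sato \cite{SS}; see also the appendix to \cite{EW}]\label{thm:SS}
Let $\sW'$ be as above and let $(Y_i)_{i \in I}$ be the components of its special
fiber. Then intersection with the $Y_i$ defines an isomorphism
$\CH_1(\sW')/\ell \to (\Z/\ell)^I$.
\end{thm}

\begin{thm}[{\cite{HW}, \cite[Lemma~27]{Wu}}]\label{thm:HW}
If $V$ is a smooth projective rationally connected variety over the function field
of a complex curve, then $A_0(V) = 0$.
\end{thm}

The last theorem applies to curves over $\overline{K}$, since this field is
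abstractly isomorphic to $\C$. It enters only through the next lemma.

\begin{lem}\label{lem:Curve}
Let $W$ be a smooth projective rationally connected variety over $K$ and let
$\chi: \CH_0(W) \to \Z/\ell$ be a homomorphism. Let $h: \Gamma \to W$ be a morphism
from a connected smooth projective $K$-scheme of dimension one. Then there is an
integer $n$ such that $\chi(h_*x) = 0$ for every closed point $x \in \Gamma$ of
degree divisible by $\ell^n$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:HW}, there are a finite extension $L/K$ and a point
$w_0 \in W(L)$ such that the image of each generic point of $\Gamma_L$ is
rationally equivalent to $w_0$ over the residue field of that generic point. By
specialization \cite[\S~20.3]{Fulton}, the same holds for each closed point $x'$ of
$\Gamma_L$. If $x'$ lies over $x \in \Gamma$, we get
\[
[k(x'):k(x)] \, \chi(h_*x) = [k(x'):L] \, \chi([w_0]).
\]
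Let $\ell^s$ be the exact power of $\ell$ dividing $[L:K]$ and assume that
$\ell^{s+1}$ divides the degree of $x$. Both $L$ and $k(x)$ contain
$L_0 = K(\pi^{1/\ell^s})$. As $[L:L_0]$ is prime to $\ell$, some factor $k(x')$ of
$k(x) \otimes_{L_0} L$ has degree prime to $\ell$ over $k(x)$. For this choice,
$\ell$ divides $[k(x'):L]$. Hence $\chi(h_*x) = 0$.
\end{proof}

\subsection{The divisor of a character}
The main result of this section is the following.

\begin{prop}\label{prop:Div}
Let $W_0$ be a smooth projective rationally connected variety of positive dimension
over $K$ and let $\chi: \CH_0(W_0) \to \Z/\ell$ be a homomorphism. Let
$g: W_0 \to \P^1$ be a morphism (possibly the constant $1$) such that $\chi$ kills
all closed points with $|g| < 1$. Then there are a birational morphism $W \to W_0$
from a smooth projective variety, a vertical Cartier divisor $D$ on a model $\sW$
of $W$, and an integer $n$ with the following properties.
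\begin{enumerate}
\item
$\chi([z]) = v_L(z,D) \bmod \ell$ for every finite extension $L/K$ and every
$z \in W(L)$.
\item
If $\gamma: \Gamma \to \sW_k$ is a $k$-morphism from a smooth projective curve over
an algebraically closed extension of $k$, then $\ell$ divides
$\deg \gamma^*\sO(D)$.
\item
If $(H,v)$ is a valued field over $K$ with $v(\pi) \in \ell^n\Gamma_v$, then
$v(z,D) \in \ell\Gamma_v$ for every $z \in W(H)$.
\item
If $(H,v)$ is a valued field over $K$ and $z \in W(H)$ satisfies $v(g(z)) > 0$,
then $v(z,D) \in \ell\Gamma_v$.
\end{enumerate}
\end{prop}
\begin{proof}
We choose a model $\sW_0$ of $W_0$ on which $g$ extends to a morphism to
$\P^1_{\sO_K}$. We let $\sW' \to \sW_0$ be as in Theorem~\ref{thm:Gabber}, with
generic fiber $W'$, and we pull $\chi$ and $g$ back to $W'$. We shall first prove
(1)--(4) on $\sW'$.

{\bf STEP~1.}
By Theorem~\ref{thm:SS}, the composite $\CH_1(\sW') \to \CH_0(W') \to \Z/\ell$ is
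given by intersection with a divisor $D' = \sum a_iY_i$. This proves (1). The
composite kills vertical curves. This proves (2) for curves over $k$, and the
general case follows by spreading out and specializing.

Let $J \subset I$ be the set of components through the center of a point
$z \in W'(H)$. Let $t_i$ be a local equation of $Y_i$ and let $m_i$ be its
multiplicity in the special fiber. Then
\begin{equation}\label{eqn:Values}
v(z,D') = \sum_{i \in J} a_i \, v(t_i(z)), \qquad
v(\pi) = \sum_{i \in J} m_i \, v(t_i(z)).
\end{equation}

{\bf STEP~2.}
Assume that $v(g(z)) > 0$. Let $y$ be a closed point in the closure of the center
of $z$. Then $g(y) = 0$. We complete the equations of the components through $y$ to
a regular system of parameters. Setting all parameters equal to each other defines
a closed point of $W'$ which specializes to $y$. Setting $t_i$ equal to the square
of all the other parameters defines a second one. Both satisfy $|g| < 1$, and the
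values of $\chi$ on them differ by $a_i$. Hence $\ell$ divides $a_i$ for all
$i \in J$. This proves (4).

{\bf STEP~3.}
Let $\ell^s$ be the largest power of $\ell$ dividing all $m_i$ with $i \in J$, and
let $m'_i = m_i/\ell^s$. We claim that $(a_i)_{i \in J}$ is a multiple of
$(m'_i)_{i \in J}$ modulo $\ell$. By \eqref{eqn:Values}, this proves (3) for any $n$
such that $\ell^n$ divides none of the $m_i$.

If the claim fails, then $a_im'_j - a_jm'_i$ is prime to $\ell$ for some
$i,j \in J$. Let $y$ be a closed point of $Y_i \cap Y_j$ lying on no other
component. We complete $t_i,t_j$ to a regular system of parameters at $y$. The
remaining parameters cut out a regular local scheme of dimension two, and hence an
integral curve in $W'$. For coprime integers $\mu,\nu \ge 1$, the equation
$t_i^{\nu} = t_j^{\mu}$ defines a regular closed point $x$ of this curve, on which
$t_i$ and $t_j$ have orders $\mu$ and $\nu$. Thus
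\[
\deg(x) = m_i\mu + m_j\nu, \qquad \chi(x) = a_i\mu + a_j\nu \bmod \ell .
\]
For any $N \ge 1$, we can take $\mu \equiv m'_j$ and $\nu \equiv -m'_i$ modulo
$\ell^N$. Then $\ell^N$ divides $\deg(x)$ while $\chi(x) \neq 0$. This contradicts
Lemma~\ref{lem:Curve} for the normalization of the curve.

{\bf STEP~4.}
By flattening \cite[5.2.2]{RG} and resolution of the generic fiber, there are a
projective birational morphism $\sW \to \sW_0$ with smooth generic fiber $W$ and a
finite flat morphism $\psi: \sW'' \to \sW$ of degree prime to $\ell$, together with
a morphism $\sW'' \to \sW'$ over $\sW_0$. Let $D''$ be the norm along $\psi$ of the
pull-back of $D'$.

Let $z \in W(H)$. We may assume that $H$ is henselian. Let $z'$ run through the
points of the fiber of $\psi$ over $z$, with residue fields $(H',v')$ and lengths
$e'$. Then
\[
v(z,D'') = \sum_{z'} e' \, [H':H] \, v'(z',D').
\]
Since $[H':H]\Gamma_{v'} \subset \Gamma_v$, properties (3) and (4) pass to $D''$. For
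$H = L$, the formula gives $v_L(z,D'') = \deg(\psi)\chi([z]) \bmod \ell$. Property
(2) passes to $D''$ because the degree of the norm of a line bundle along a finite
flat morphism of curves is the degree of the line bundle. It remains to multiply
$D''$ by an inverse of $\deg(\psi)$ modulo $\ell$.
\end{proof}

\section{Review of the Fargues--Fontaine curve}\label{sec:FF}
We collect here the facts that we need from \cite{FF} and \cite[Chap.~II]{FS}. We
fix a complete algebraically closed non-archimedean field $C_0$ containing $\F_q$,
with a non-trivial real valuation $v$. The letter $C$ always denotes a complete
algebraically closed extension of $C_0$. Its maximal ideal is $\fm_C$ and its
residue field is $\wt{C}$.

\subsection{Gauss valuations}\label{sec:Gauss}
The ring $B_C$ is the completion of the ring of sums
$\sum_{n \gg -\infty} [a_n]\pi^n$, with $a_n \in C$ bounded, for the valuations
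\[
v_r\Big(\sum [a_n]\pi^n\Big) = \inf_n \, (v(a_n) + nr), \qquad r > 0.
\]
It is a domain containing $K$, and $v_r = r v_K$ on $K$. For $h \neq 0$, the function
$r \mapsto v_r(h)$ is concave and piecewise affine with integer slopes. Its breaks
lie in $v(C^{\times})$.

If $r = v(c)$, then $v_r$ has value group $v(C^\times)$ and residue field
$\wt{C}(u)$, where $u$ is the residue of $\pi/[c]$. Suppose in this case that
$h \in {\rm Frac}(B_C)$ has $v_r(h) = v(a)$, and let $\bar{h}$ be the residue of
$h/[a]$. Then the right and left slopes of $h$ at $r$ are $\ord_0(\bar{h})$ and
$-\ord_\infty(\bar{h})$.

There is a similar ring $B_A$ for a perfectoid $C_0$-algebra $A$. We shall use
repeatedly the following fact.
\begin{equation}\label{eqn:Cont}
\parbox{0.85\textwidth}{For $h \in B_A$ and $r > 0$, the function
$s \mapsto v_r(h(s)) \in \mathbb{R} \cup \{\infty\}$ is continuous on the Berkovich
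spectrum of $A$.}
\end{equation}
It is clear for finite sums $\sum [a_n]\pi^n$, and follows in general by taking
uniform limits.

\subsection{The curve and its vector bundles}\label{sec:Bundles}
Let $P_d(C) = B_C^{\varphi = \pi^d}$. This is an $E$-Banach space for the norm
$\|h\| = e^{-v_1(h)}$. We have $P_0 = E$. For $d \ge 1$, every element of $P_d$ is a
product of $d$ elements of $P_1$. The map
\[
t: \fm_C \to P_1(C), \qquad t(a) = \sum_{n \in \Z} [a^{q^{-n}}]\pi^n
\]
is a homeomorphism. It satisfies $t(a^q) = \pi t(a)$, and $\|t(a)\| \to \infty$ as
$|a| \to 1$. It identifies the functor $P_1$ with the perfectoid open unit disc $\D$
over $C_0$.

The curve $\X_C = {\rm Proj}(\bigoplus_d P_d(C))$ is an integral Dedekind scheme. Its
closed points correspond to the $E$-lines in $P_1(C)$. They have degree one, and
their residue fields are algebraically closed of characteristic zero. We denote its
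function field by $M_C \subset {\rm Frac}(B_C)$. The morphism $\X_C \to \X_{C_0}$
preserves uniformizers at the points over closed points.

Every vector bundle on $\X_C$ is a direct sum of stable bundles $\sO(\lambda)$,
$\lambda \in \Q$. These are compatible with extension of $C$, and slopes add in tensor
products. The space $H^0(\sO(\lambda))$ is zero, $E$ or infinite-dimensional over $E$,
according as $\lambda$ is negative, zero or positive.

We call a bundle \emph{positive} if all its slopes are positive; the zero bundle is
allowed. Torsion-free quotients and extensions of positive bundles are positive. So
is a bundle containing a positive subsheaf of full rank. A proper subsheaf of a
positive bundle has strictly smaller degree.

\subsection{The Jacobian criterion}
For a perfectoid space $S$ over $C_0$, let $\X_S$ be the relative adic curve. Let
$Z \to \X_S$ be smooth and Zariski closed in an open subset of some $\P^N_{\X_S}$. Let
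$\sM_Z$ be the functor which sends $S' \to S$ to the set of sections of $Z$ over
$\X_{S'}$. Let $\sM_Z^{\sm} \subset \sM_Z$ be the open subfunctor of sections along
which $T_{Z/\X_S}$ is positive at all geometric points.

\begin{thm}[Fargues--Scholze, {\cite[Theorem~IV.4.2]{FS}}]\label{thm:FS}
The functor $\sM_Z$ is a locally spatial diamond and $\sM_Z^{\sm} \to S$ is
cohomologically smooth. In particular, this map is universally open
\cite[Proposition~23.11]{Scholze}.
\end{thm}

We shall apply this to analytifications of smooth quasi-projective schemes. Sections
over a geometric point are then algebraic, by GAGA for line bundles on the curve.

\section{Proof of Theorem~\ref{thm:Free}}\label{sec:Free}
In this section, we write $M = M_C$ and $M_0 = M_{C_0}$. The letter $F$ denotes a
subfield of $M$ which is finitely generated over $M_0$. All derivations are
$M_0$-linear. We let $T(F) = \Der(F,M)$, a finite-dimensional $M$-vector space.

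\subsection{Integral derivations}
For a closed point $\fp \in \X_C$, let $\wh{\sO}_\fp$ be the completed local ring and
$M_\fp$ its field of fractions. Let $\fd_\fp$ be the module of derivations of $M_\fp$
which preserve $\wh{\sO}_\fp$. It is closed under brackets. Let
$T_\fp(F) \subset \Der(F,M_\fp) = T(F) \otimes_M M_\fp$ be the image of $\fd_\fp$.

\begin{lem}\label{lem:Extend}
A derivation $\partial: F \to M_\fp$ lies in $T_\fp(F)$ if and only if, for every
$h \in F^\times$, one has $\ord_\fp(\partial h/h) \ge -1$, and
$\ord_\fp(\partial h/h) \ge 0$ when $\ord_\fp(h) = 0$.
\end{lem}
\begin{proof}
The conditions are clearly necessary. Assume that they hold and that $\ord_\fp$ is
non-trivial on $F$. Then $\partial$ extends by continuity to the completion of $F$.
As the residue characteristic is zero, this completion is $\kappa_F((h))$. We can
write $M_\fp = \kappa((\xi))$ with $\kappa \supset \kappa_F$ and $\xi^e = h$. We extend
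$\partial: \kappa_F \to \wh{\sO}_\fp$ to $\kappa$ by means of a transcendence basis, and
we set $\partial\xi = \partial h/(e\xi^{e-1}) \in \wh{\sO}_\fp$. This defines the desired
element of $\fd_\fp$. If $\ord_\fp$ is trivial on $F$, we choose $\kappa \supset F$ and
set $\partial \xi = 0$.
\end{proof}

We call a coherent subsheaf of the constant sheaf $T(F)$ \emph{integral} if its stalk
at $\fp$ lies in $T_\fp(F)$ for every $\fp$. Let $G \subset F^\times$ be a finite set
which generates $F$ over $M_0$. Imposing the conditions of Lemma~\ref{lem:Extend} only
for $h \in G$ defines a vector bundle $\sE_G$ with generic fiber $T(F)$.

As $G$ grows, the positive parts of the $\sE_G$ decrease. Their degrees are
non-negative integers, so they stabilize to a bundle $\sN(F)$. By
Lemma~\ref{lem:Extend}, this is the largest positive integral subsheaf of $T(F)$. We
denote its generic fiber by $N(F)$. For $F \subset F'$, restriction maps $\sN(F')$ into
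$\sN(F)$.

\begin{lem}\label{lem:Max}
Let $\sG$ be a positive bundle and let $\beta$ be an $M$-linear map from its generic
fiber to $T(F)/N(F)$. Assume that for every $\fp$, the module $\beta(\sG_\fp)$ lies in
the image of $T_\fp(F)$ in $(T(F)/N(F)) \otimes M_\fp$. Then $\beta = 0$.
\end{lem}
\begin{proof}
Let $U \subset T(F)$ be the preimage of the image of $\beta$. The module
$T_\fp(F) \cap (U \otimes M_\fp)$ contains $\sN(F)_\fp$, its image contains
$\beta(\sG_\fp)$, and it is contained in the completed stalk of $\sE_G \cap U$. It is
therefore a lattice, and it equals that completed stalk for almost all $\fp$. These
lattices define an integral subsheaf $\sU$ with generic fiber $U$. Both $\sU \cap N(F)$
and the quotient by it contain positive subsheaves of full rank. Hence $\sU$ is
positive, and $U = N(F)$.
\end{proof}

\subsection{Existence of vector fields}
The next result is the only analytic step in the proof.

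\begin{prop}\label{prop:Exist}
If $\sN(F) = 0$, then $F = M_0$.
\end{prop}
\begin{proof}
We choose $G$ such that $\sE_G$ has no positive slope. Then $H^0(\sE_G)$ is
finite-dimensional over $E$. We factor each $h \in G$ as $c_h\prod_{i=1}^m t_i^{n_{hi}}$
with $c_h \in E^\times$ and $\sum_i n_{hi} = 0$. Here the $t_i = t(a_i) \in P_1(C)$ are
pairwise non-proportional, and each of them occurs for some $h$. It suffices to show
that all $a_i$ lie in $C_0$. We write $\mathbf{t} = (t_1, \ldots, t_m)$.

{\bf STEP~1.}
Consider the homogeneous polynomial relations among the $t_i$ with coefficients in
$\bigoplus_d P_d(C_0)$. We choose finitely many of them whose gradients at $\mathbf{t}$
have the same span, up to homogeneous scalars, as the gradients of all of them. They
define a polynomial map $\Phi: P_1(C)^m \to \bigoplus_j P_{d_j}(C)$ with
$\Phi(\mathbf{t}) = 0$. Let $d\Phi$ be its differential at $\mathbf{t}$. We claim that
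$\mathbb{T} = {\rm Ker}(d\Phi)$ is finite-dimensional over $E$.

An element $(u_i) \in \mathbb{T}$ defines a derivation $\partial \in T(F)$ with
$\partial h/h = \sum_i n_{hi}u_i/t_i$ for $h \in G$. This formula shows that
$\partial \in H^0(\sE_G)$. If $\partial = 0$, it also shows that no $u_i/t_i$ has a pole,
so that $u_i \in Et_i$. This proves the claim.

{\bf STEP~2.}
We claim that $\|d\Phi(u)\| \ge c \cdot \dist(u,\mathbb{T})$ for some $c > 0$ and all $u$.
Otherwise, there is a bounded sequence $u_n$ with $\dist(u_n,\mathbb{T}) \ge 1$ and
$d\Phi(u_n) \to 0$. By means of $t$, we view it in a compact Berkovich polydisc over $C$
and we choose a cluster point. By \eqref{eqn:Cont}, this gives an extension $C'$ of $C$
and an element $u \in P_1(C')^m$ with $d\Phi(u) = 0$ and $u \notin \mathbb{T}$.

On the other hand, $d\Phi$ is induced by a map of vector bundles. Its kernel has no
positive slope, by STEP~1. So the global sections of this kernel do not change from $C$
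to $C'$. This contradiction proves the claim.

Let $\Sigma$ be the set of zeros of $\Phi$ in a small closed ball around $\mathbf{t}$. For
$\mathbf{t}',\mathbf{t}'' \in \Sigma$, Taylor's formula gives
$\|d\Phi(\mathbf{t}'-\mathbf{t}'')\| \le \epsilon\|\mathbf{t}'-\mathbf{t}''\|$, where
$\epsilon$ tends to zero with the radius. By the claim, a fixed continuous projection
onto $\mathbb{T}$ is isometric on $\Sigma$ once the radius is small. Hence $\Sigma$ is
compact.

{\bf STEP~3.}
Let $C_j \subset C$ be the completed algebraic closure of $C_0(a_1, \ldots, a_j)$. Suppose
that $C_m \neq C_0$, and let $j$ be minimal with $C_j = C_m$. For $c \in C_{j-1}$ with
$|c| < \dist(a_j,C_{j-1})$, the substitution $a_j \mapsto a_j + c$ is an isometric
automorphism of the completion of $C_{j-1}(a_j)$. These automorphisms tend pointwise to
the identity as $c \to 0$.

Each $a_i$ is a limit of elements algebraic over this completion. By continuity of
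roots, for all small $c$ we can therefore choose an isometric extension $\sigma_c$ to
$C_m$ such that $\sigma_c(\mathbf{t})$ lies in the above ball. As $\sigma_c$ fixes $C_0$,
we have $\sigma_c(\mathbf{t}) \in \Sigma$. The $j$-th projection of the compact set
$t^{-1}(\Sigma)$ thus contains a translate of a ball in $C_{j-1}$. This is absurd, since
$C_{j-1}$ is not locally compact.
\end{proof}

\subsection{Algebraicity of the leaves}
We can now prove the key result of this section.

\begin{prop}\label{prop:Full}
For every $F$, we have $N(F) = T(F)$.
\end{prop}
\begin{proof}
Restriction of derivations to a subfield is surjective. We may therefore enlarge $F$.

{\bf STEP~1.}
We choose a transcendence basis $(g_j)$ of $F/M_0$, ordered so that $N(F)$ has a basis
\[
\partial_i = \frac{\partial}{\partial g_i} + \sum_{j > n} p_{ij}\frac{\partial}{\partial g_j},
\qquad 1 \le i \le n, \quad p_{ij} \in M.
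\]
Let $F^+ = F(p_{ij})$. It is the field of definition of the subspace $N(F)$ of
$\Der(F,F) \otimes_F M$, so it does not depend on the choices. We claim that the kernel
of $\sN(F^+) \to \sN(F)$ has only negative slopes.

Let $\sG$ be its part with slopes $\ge 0$. We define $\beta$ on the generic fiber of the
positive bundle $\sG \otimes \sN(F)$ by
$\beta(\delta \otimes \partial_i) = \sum_j \delta(p_{ij}) \, \partial/\partial g_j$. Let
$\delta \in \sG_\fp$ and $\partial = \sum c_i\partial_i \in \sN(F)_\fp$, and extend them to
$\wt{\delta},\wt{\partial} \in \fd_\fp$. Since $\wt{\delta}$ kills $F$, we have
\[
[\wt{\delta},\wt{\partial}]|_F = \sum_i \wt{\delta}(c_i)\partial_i + \beta(\delta \otimes \partial).
\]
By Lemma~\ref{lem:Max}, we get $\delta(p_{ij}) = 0$ for all $i,j$. So $\delta = 0$, which
proves the claim.

It follows that $\deg \sN(F^+) \le \deg \sN(F)$, with equality only if the restriction map
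is an isomorphism. We set $F_0 = F$ and $F_{m+1} = F_m^+$. After replacing $F$ by some
$F_m$, we may assume that all maps $\sN(F_{m+1}) \to \sN(F_m)$ are isomorphisms. We write
$\sN$ for this bundle. By Proposition~\ref{prop:Exist}, we may assume that its rank $n$ is
positive.

{\bf STEP~2.}
Each $\partial_i$ now extends uniquely to an element of $N(F_m)$, for all $m$, and $F_{m+1}$
is generated over $F_m$ by the sets $\partial_i(F_m)$. So the $\partial_i$ are derivations of
$F_\infty = \bigcup F_m$ into itself.

We claim that they commute. Let $\delta = \sum c_i\partial_i$ and
$\delta' = \sum c'_j\partial_j$ lie in $\sN_\fp$, and extend them from $F_{m+1}$ to
$\wt{\delta}, \wt{\delta}' \in \fd_\fp$. On $F_m$, we have
$[\wt{\delta},\wt{\delta}'] \equiv \sum c_ic'_j[\partial_i,\partial_j]$ modulo the span of the
$\partial_i$. Lemma~\ref{lem:Max}, applied to $\sN \otimes \sN$, shows that
$[\partial_i,\partial_j]|_{F_m} \in N(F_m)$. This derivation kills $g_1, \ldots, g_n$, so it is
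zero.

We thus get a Taylor homomorphism
\[
\Theta: F_\infty \to M[[\epsilon_1, \ldots, \epsilon_n]], \qquad
\Theta(h) = \sum_\alpha \partial^\alpha(h) \, \epsilon^\alpha/\alpha! .
\]
Let $F' \subset F_\infty$ be the field of common constants of the $\partial_i$. By the
Wronskian criterion, elements of $F_\infty$ are linearly independent over $F'$ if and only
if their images under $\Theta$ are linearly independent over $M$.

{\bf STEP~3.}
We claim that $FF'$ has transcendence degree at most $n$ over $F'$. Let
$h_1 = 1, h_2, \ldots, h_s$ generate $F$ over $M_0$. Let $\Delta$ be the divisor on $\X_C$ with
multiplicities $-\min_i \ord_\fp(h_i)$. For $b \ge 1$, let $\sV_b$ be the image of the map
\[
\bigoplus_{|\alpha| = b} \sO(-b\Delta) \to M[[\epsilon_1, \ldots, \epsilon_n]], \qquad
(c_\alpha) \mapsto \sum_\alpha c_\alpha \Theta(h^\alpha).
\]
Its rank $\rho_b$ is the dimension of the $F'$-span of the monomials $h^\alpha$ of degree $b$.
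As it is a quotient of a semistable bundle, we have $\deg \sV_b \ge -b\rho_b \deg\Delta$.

We filter $\sV_b$ by the order of vanishing in $\epsilon$. The leading term embeds the generic
fiber of ${\rm gr}^j\sV_b$ in the space of symmetric $j$-linear forms on $N(F)$. We check that
it maps ${\rm gr}^j\sV_b$ into the dual of $\sN^{\otimes j}$.

Fix $\fp$, and let $h$ be one of the $h_i$ of least order at $\fp$. Consider a local section
$\sum c_\alpha\Theta(h^\alpha)$ of order at least $j$. It has the same terms of degree $\le j$
as $\sum (c_\alpha h^b) \, \Theta(h^\alpha/h^b)$. Here $c_\alpha h^b$ and $h^\alpha/h^b$ are
regular at $\fp$. Let $\delta_1, \ldots, \delta_j \in \sN_\fp$, and extend them from $F_j$ to
elements $\wt{\delta}_i \in \fd_\fp$. On $F$, the operator $\wt{\delta}_1 \cdots \wt{\delta}_j$ is
an $M_\fp$-linear combination of the $\partial^{\alpha'}$ with $|\alpha'| \le j$, and its symbol is
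$\delta_1 \cdots \delta_j$. So the value of the leading form on $(\delta_1, \ldots, \delta_j)$ is
\[
\sum_\alpha (c_\alpha h^b) \, \wt{\delta}_1 \cdots \wt{\delta}_j (h^\alpha/h^b) \in \wh{\sO}_\fp,
\]
as required.

Let $\mu > 0$ be the least slope of $\sN$ and let $\rho_{b,j}$ be the rank of ${\rm gr}^j\sV_b$.
We obtain
\[
\mu \sum_j j\rho_{b,j} \le -\deg\sV_b \le b\rho_b\deg\Delta, \qquad
\rho_{b,j} \le \binom{j+n-1}{n-1}.
\]
The pieces with $j \le 2b\deg\Delta/\mu$ therefore account for at least half of $\rho_b$. Hence
$\rho_b = O(b^n)$, which proves the claim.

{\bf STEP~4.}
The elements $g_1, \ldots, g_n$ are algebraically independent over $F'$, since
$\partial_ig_j = \delta_{ij}$ for $i,j \le n$. By STEP~3, there is a subfield $F'' \subset F'$,
finitely generated over $M_0$, such that $FF''$ is algebraic over $F''(g_1, \ldots, g_n)$. Then
$FF''$ is stable under the $\partial_i$, so it equals $F_\infty$. It follows that $F_\infty = F_m$
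for some $m$, and that $N(F_m)$ is the space of all derivations which kill $F''$.

Thus $T(F_m)/N(F_m) = T(F'')$. The map $T_\fp(F_m) \to T_\fp(F'')$ is surjective by definition.
Lemma~\ref{lem:Max}, applied to $\sG = \sN(F'')$, gives $\sN(F'') = 0$. By
Proposition~\ref{prop:Exist}, we get $F'' = M_0$. Hence $N(F_m) = T(F_m)$.
\end{proof}

\subsection{End of the proof}
Let $z: \X_C \to Z$ be as in Theorem~\ref{thm:Free}. The generic fiber of $Z \to \X_{C_0}$ is
regular over a field of characteristic zero, and hence smooth. Suppose that $z(\fp)$ lies over a
closed point. A uniformizer at that point remains a uniformizer at $\fp$. So it does not lie in
the square of the maximal ideal of $z(\fp)$. The fiber is therefore regular at $z(\fp)$, and
$Z \to \X_{C_0}$ is smooth there.

Let $F \subset M$ be the function field of $Z$. The stalk of $z^*T_{Z/\X_{C_0}}$ at $\fp$ consists
of the elements of $T(F)$ which map $\sO_{Z,z(\fp)}$ into $\sO_\fp$. So this bundle contains
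$\sN(F)$, which has full rank by Proposition~\ref{prop:Full}. It is therefore positive.
$\hfill\square$

\section{The slope of a point over the curve}\label{sec:Slope}
In this section, we fix $W$, $\sW$, $D$, $g$ and $\chi$ as in Proposition~\ref{prop:Div}. We choose
a very ample line bundle $\sL$ on $\sW$ such that $\sL(D)$ is globally generated. We embed $W$ in
$\P^N$ by a basis of $H^0(\sW,\sL)$. Generators of $H^0(\sW,\sL(D))$ become linear forms
$\lambda_j$ over $K$. After replacing $E$ by a finite unramified extension, we may assume that
$W \subset \P^N$ and $g$ are defined over $E$.

\subsection{Definition of the slope}
A point $z \in W(M_C)$ is the same as a morphism $\X_C \to W$. Its \emph{degree} is that of
$z^*\sO(1)$. The points of degree at most $d$ are those given by a non-zero tuple
$(z_0, \ldots, z_N) \in P_d(C)^{N+1}$ satisfying the equations of $W$. We view $z$ as a point over
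the extension ${\rm Frac}(B_C)$ of $K$, and we set
\begin{equation}\label{eqn:phi}
\phi_z(r) = v_r(z,D) = \min_i v_r(z_i) - \min_j v_r(\lambda_j(z)).
\end{equation}
This is a piecewise affine function of $r > 0$ with integer slopes.

\begin{lem}\label{lem:Slope}
All slopes of $\phi_z$ are congruent modulo $\ell$.
\end{lem}
\begin{proof}
We compare the two slopes at a break $r = v(c)$. The center of $v_r$ defines a morphism
$\gamma: \P^1_{\wt{C}} \to \sW_k$. We choose $a \in C$ with $v(a) = \phi_z(r)$. The canonical rational
section of $\sO(D)$, divided by $[a]$, reduces to a non-zero rational section $\sigma$ of
$\gamma^*\sO(D)$. By \S~\ref{sec:Gauss}, the right slope minus the left slope equals
$\ord_0(\sigma) + \ord_\infty(\sigma)$.

For $\alpha \in \wt{C}^\times$, let $v_{r,\alpha}$ be the composite of $v_r$ with $\ord_\alpha$. We
identify its value group with $v(C^\times) \oplus \Z$ by means of the Teichm\"uller elements. Then
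\[
v_{r,\alpha}(\pi) = (r,0), \qquad v_{r,\alpha}(z,D) = (\phi_z(r),\ord_\alpha(\sigma)).
\]
The first value is divisible. So $\ell$ divides $\ord_\alpha(\sigma)$ by
Proposition~\ref{prop:Div}(3). It also divides the degree of the divisor of $\sigma$, by
Proposition~\ref{prop:Div}(2). The lemma follows.
\end{proof}

We let $\slp(z) \in \Z/\ell$ be the common class of these slopes. It does not change when we extend
$C$.

\begin{lem}\label{lem:Zero}
If $v_r(g(z)) > 0$ for some $r$, then $\slp(z) = 0$.
\end{lem}
\begin{proof}
The map which sends $h$ to the pair consisting of $v_r(h)$ and its right derivative in $r$ is a
valuation with values in $\mathbb{R} \times \Z$, ordered lexicographically. We apply
Proposition~\ref{prop:Div}(4) to it and look at the second coordinate.
\end{proof}

\subsection{The slope in families}
The slope does not jump, even when the degree drops.

\begin{lem}\label{lem:Loc}
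Let $A$ be a perfectoid $C_0$-algebra and let $z_0, \ldots, z_N \in B_A^{\varphi = \pi^d}$. Let $S$ be a
subset of the Berkovich spectrum of $A$ at each point of which this tuple is non-zero and satisfies
the equations of $W$. Then $s \mapsto \slp(z(s))$ is locally constant on $S$.
\end{lem}
\begin{proof}
Each of the two minima in \eqref{eqn:phi} is concave in $r$ with integer slopes, and is continuous in
$s$ by \eqref{eqn:Cont}. Given $s_0$, we choose an interval $[r-\epsilon,r+\epsilon]$ on which both are
affine for $s = s_0$. Let $m$ be the slope of one of them. For $s$ near $s_0$, its chords over the two
halves of the interval have slopes within $1/2$ of $m$. By concavity, its one-sided slopes at $r$ lie
between these. As they are integers, they equal $m$.
\end{proof}

A line bundle on a relative curve $\X_S$ has locally constant degree $d$, and is isomorphic to $\sO(d)$
pro-\'etale locally on $S$ \cite[\S~II.2]{FS}. We therefore get the following.

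\begin{cor}\label{cor:Loc}
Let $Z$ be as in Theorem~\ref{thm:FS}, equipped with a morphism to $W$. Then the degree and the slope of
the induced point of $W$ are locally constant functions on $|\sM_Z|$. Their values at a point depend only
on its generization of rank one.
\end{cor}

\section{Proof of Theorem~\ref{thm:Fib}}\label{sec:Fib}
We begin with a variant of a construction of Koll\'ar \cite{Kollar99}.

\subsection{A rational curve through the given point}
\begin{lem}\label{lem:Comb}
Let $f: W \to \P^1$ be as in Theorem~\ref{thm:Fib} and let $w \in W(K)$ lie on a smooth rationally connected
fiber. Then there is a morphism $\gamma: \P^1_K \to W$ into the smooth locus of $f$ such that
$\gamma(0) = w$, the map $f \circ \gamma$ is non-constant, and $\gamma^*T_{W/\P^1}$ is ample.
\end{lem}
\begin{proof}
By \cite{GHS} and \cite[IV.6.10]{KollarBook}, there is a section of $f$ through $w$ along which
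$T_{W/\P^1}$ is ample. It is defined over a finite extension $L/K$. We attach it, at $w$, to a closed point
of $\P^1_K \setminus \{0,1\}$ with residue field $L$. We map the handle $\P^1_K$ constantly to $w$. This gives
a map from a nodal curve of genus zero over $K$, with marked points $0$ and $1$, to the smooth locus of $f$.

On this curve, the groups $H^1(T_W(-[0]))$ and $H^1(T_{W/\P^1}(-[0]-[1]))$ vanish. By the first vanishing, the
deformations of the pointed map which send $0$ to $w$ are unobstructed and smooth the nodes. Since $K$ is
henselian, a smoothing exists over $K$, and we may require any Zariski open condition satisfied by the
original map. The second vanishing then gives the ampleness.
\end{proof}

\subsection{The continuity argument}
We now prove the theorem. The variety $W$ is rationally connected by \cite{GHS}. We choose $j$ with
$|\pi|^{-j} \ge R$ and apply Proposition~\ref{prop:Div} to $g = 1/(\pi^jf)$. Rational points lift along
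birational morphisms of smooth projective varieties, by the Lang--Nishimura lemma. So we may replace $W$ by the
modification found there.

By Proposition~\ref{prop:Div}(1), the function $w \mapsto \chi([w])$ is locally constant on $W(K)$. Every
non-empty open subset of $W(K)$ is Zariski dense. We may therefore assume that $w$ lies on a smooth rationally
connected fiber. We let $\gamma$ be as in Lemma~\ref{lem:Comb}, and $d \ge 1$ its degree in the embedding of
\S~\ref{sec:Slope}. We may assume that $f$, $w$ and $\gamma$ are defined over $E$.

{\bf STEP~1.}
We choose non-proportional elements $t_0,t_1 \in P_1(C_0)$. They define a morphism
$(t_1:t_0): \X_{C_0} \to \P^1$ of degree one. Let $z^0$ be its composite with $\gamma$. After multiplying $t_1$ by
a large power of $\pi$, the element $t_1/t_0$ is as small as we wish for all $v_r$ with $1 \le r \le 2$. Then
\eqref{eqn:phi} gives $\phi_{z^0}(r) = r \, v_K(w,D)$ on this interval. Hence $\slp(z^0) = \chi([w])$.

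We write $f(z^0) = Q_1/Q_0$, where $Q_0,Q_1 \in P_e(C_0)$ have no common zero and $e = \deg(f \circ \gamma) \ge 1$.
For $a \in \fm_C$, we set
\[
f_a = \frac{Q_1 + t(a)t_0^{e-1}}{Q_0} \in M_C .
\]
For $0 < \tau < 1$, let $\eta_\tau \in \D$ be the Gauss point of radius $\tau$. We say that $a$ is
\emph{$\tau$-generic} if it maps to $\eta_\tau$, that is, if $|a-c| = \max(\tau,|c|)$ for all $c \in C_0$.

Let $\Lambda$ be the set of $\tau \in (0,1)$ for which there are a field $C$, a $\tau$-generic element $a \in C$ and
a point $z \in W(M_C)$ such that
\begin{equation}\label{eqn:Lambda}
f(z) = f_a, \qquad \deg(z) \le d, \qquad \slp(z) = \chi([w]).
\end{equation}
We shall show that $\Lambda = (0,1)$. This will finish the proof. Indeed, $v_1(f_a)$ tends to $-\infty$ as $|a|$
tends to $1$. So $v_1(g(z)) > 0$ for $\tau$ near $1$, and Lemma~\ref{lem:Zero} gives $\chi([w]) = 0$.

{\bf STEP~2.}
We show that $\Lambda$ is non-empty. Let $S \subset \D$ be a small closed disc around the origin, with coordinate
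$a$. The numerator and the denominator of $f_a$ have no common zero on $\X_S$. So $f_a$ is a morphism
$\X_S \to \P^1$. Let $Z \to \X_S$ be the pull-back of the smooth locus of $f$.

The point $z^0$ defines a point of $\sM_Z^{\sm}$ over the origin, by Lemma~\ref{lem:Comb}. By
Corollary~\ref{cor:Loc}, it has an open neighborhood on which the degree is $d$ and the slope is $\chi([w])$. The
image of this neighborhood in $S$ is open by Theorem~\ref{thm:FS}. It therefore contains $\eta_\tau$ for all small
$\tau$.

{\bf STEP~3.}
We show that $\Lambda$ is closed. We fix $\theta \in (0,1)$. A point of degree at most $d$ has homogeneous
coordinates $z_i = \prod_{m=1}^d t(a_{im})$. Using the relation $t(a^q) = \pi t(a)$ and rescaling the tuple, we can
arrange that
\[
\theta^q \le \max_i |a_{i1}| \le \theta, \qquad \theta^q \le |a_{im}| \le \theta \quad (m \ge 2).
\]
For any $\tau_1 < 1$, these inequalities and $|a| \le \tau_1$ define a compact subset of a perfectoid Berkovich
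polydisc over $C_0$, with coordinates $a$ and $a_{im}$. The tuple $(z_i)$ is non-zero at each of its points.

We impose the bihomogeneous equations of the graph of $f$ on the pair formed by $(z_i)$ and
$(Q_1 + t(a)t_0^{e-1} : Q_0)$. This is a closed condition by \eqref{eqn:Cont}. Among its solutions, the condition
$\slp(z) = \chi([w])$ is closed by Lemma~\ref{lem:Loc}. The resulting compact set has closed image in the Berkovich
disc with coordinate $a$. As $\tau \mapsto \eta_\tau$ is continuous, $\Lambda \cap (0,\tau_1]$ is closed in
$(0,\tau_1]$.

{\bf STEP~4.}
We show that $\Lambda$ is open. Let $(C,a,z)$ satisfy \eqref{eqn:Lambda} with $a$ being $\tau$-generic. Let
$\mathbb{V} \to \X_{C_0}$ be the total space of $\sO(1)$. The pair $(z,t(a))$ defines a morphism
$\X_C \to W \times_E \mathbb{V}$ over $\X_{C_0}$. Let $Z_0$ be the reduced closure of its image. The equations which
express $f(z) = f_a$ hold identically on $Z_0$.

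The scheme $\X_{C_0}$ is Dedekind of characteristic zero, and hence excellent. So $Z_0$ has a projective resolution of
singularities \cite{Temkin}. Our morphism lifts to a dominant morphism $\wt{z}$ to this resolution, by the valuative
criterion. Let $Z$ be the smooth locus of the resolution over $\X_{C_0}$. By Theorem~\ref{thm:Free}, the morphism
$\wt{z}$ is a point of $\sM_Z^{\sm}$.

A geometric point $y$ of $\sM_Z$ gives a point $z(y)$ of $W$ and a section $t(a(y))$ of $\sO(1)$, with
$f(z(y)) = f_{a(y)}$. Here $y \mapsto a(y)$ is a morphism $\sM_Z \to \D$. We choose $\epsilon \in |C_0^\times|$ with
$\epsilon < \tau$. Let $\sU \subset \sM_Z^{\sm} \times_{C_0} \D$ be the locus of pairs $(y,a')$ such that
\[
\deg z(y) \le d, \qquad \slp(z(y)) = \chi([w]), \qquad |a(y) - a'| \le \epsilon .
\]
It is open by Corollary~\ref{cor:Loc}. Its image $U \subset \D$ is open by Theorem~\ref{thm:FS}.

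Since $\wt{z}$ is a morphism of schemes, the pair $(\wt{z},a)$ defines a map ${\rm Spa}(C,C^+) \to \sU$ for every open
and bounded valuation subring $C^+ \subset C$ containing $\sO_{C_0}$. Hence $U$ contains all specializations of
$\eta_\tau$ in the adic disc. These form the fiber over $\eta_\tau$ of the map to the Berkovich disc, and this map is
closed. So $U$ contains $\eta_{\tau'}$ for all $\tau'$ near $\tau$.

For such a $\tau' > \epsilon$, we get a geometric point $(y,a')$ of $\sU$ of rank one with $a'$ being $\tau'$-generic.
Then $a(y)$ is $\tau'$-generic too, and $(a(y),z(y))$ satisfies \eqref{eqn:Lambda}. Thus $\tau' \in \Lambda$. This shows
that $\Lambda = (0,1)$ and proves Theorem~\ref{thm:Fib}.
$\hfill\square$

\section{Proof of Theorem~\ref{thm:Main} and its applications}\label{sec:Main}
We now deduce the remaining results of the introduction.

\subsection{Proof of Theorem~\ref{thm:Main}}
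The variety and any given 0-cycle on it descend to a finite extension of $\Q_p^{\nr}$, and $A_0(X)$ has finite exponent.
So we may assume that $K = E^{\nr}$, and it suffices to show that $A_0(X)/\ell = 0$ for every $\ell \neq p$. We may also
assume that $\dim(X) > 0$. As $A_0(X)$ is a direct summand of $\CH_0(X)$, we have to show that every homomorphism
$\chi: \CH_0(X) \to \Z/\ell$ kills $A_0(X)$.

We apply Proposition~\ref{prop:Div} to $X$ with $g = 1$. Its parts (1) and (3), with the Lang--Nishimura lemma, give an
integer $n$ such that
\begin{equation}\label{eqn:Large}
\chi([x]) = 0 \quad \text{for all } x \in X(L), \text{ whenever } \ell^n \text{ divides } [L:K].
\end{equation}
Every 0-cycle of degree zero is a difference of two effective cycles of the same degree $m > 0$, and we may assume that
$\ell^n$ divides $m$. It therefore suffices to show that $\chi(\alpha) = 0$ for an effective cycle $\alpha$ of such a degree.

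We write $\alpha$ as the push-forward of a morphism ${\rm Spec}(K[T]/(h)) \to X$. Here $h$ is a monic separable polynomial of
degree $m$, which we choose prime to $T^m - \pi$. The equation
\begin{equation}\label{eqn:Pencil}
h(T) + s(T^m - \pi) = 0
\end{equation}
defines a finite cover $\P^1_T \to \P^1_s$ of degree $m$. It is \'etale over an open subset $U$ containing $0$ and $\infty$. Let
$U' \to U$ be this \'etale cover, and let $W^o \to U$ be the Weil restriction of $X \times U'$ along it. This morphism is smooth
and projective, with geometric fibers $X_{\overline{K}}^m$. We extend it to a morphism $f: W \to \P^1$ from a smooth projective
variety. The cycle $\alpha$ gives a point $w \in W^o(K)$ over $s = 0$.

The closure of the universal cycle defines a correspondence $\CH_0(W) \to \CH_0(X)$. It sends a closed point $y \in W^o$ to the
push-forward of the corresponding morphism $y \times_U U' \to X$. Let $\chi_W$ be its composite with $\chi$. Then
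$\chi_W([w]) = \chi(\alpha)$.

Suppose that $|s|$ is large. Then $s$ lies in $U$, and every root $T$ of \eqref{eqn:Pencil} satisfies $|T^m - \pi| < |\pi|$. So
any finite extension of $K$ containing such a root has degree divisible by $m$. By \eqref{eqn:Large}, the character $\chi_W$
kills all closed points $y$ with $|f(y)|$ large. Theorem~\ref{thm:Fib} now gives $\chi(\alpha) = 0$.
$\hfill\square$

\subsection{Proof of Corollary~\ref{cor:Appl}}
Part (1) follows from Theorem~\ref{thm:Main}, because the index of $X$ is a power of $p$ \cite{ELW}. Part (3) follows because the
Chow group over $E^{\nr}$ is the colimit of the Chow groups over the finite unramified extensions of $E$.

For (2), recall that smooth Fano varieties of dimension $d$ in characteristic zero are rationally connected and form a bounded
family \cite[V.2]{KollarBook}. So there is a family of them over a $\Q$-scheme $H$ of finite type such that each of them, over any
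field of characteristic zero, is the fiber at a point of $H$ with values in that field.

Over each generic point of $H$, some positive multiple of the difference of the two projections of $X \times X$ is rationally
equivalent to zero over the function field of $X \times X$ \cite[Proposition~11]{CT05}. This relation spreads out over an open subset
of $H$. By specialization and Noetherian induction, one integer $N$ kills the difference of any two rational points of any fiber, over
any field. The fibers also carry 0-cycles of one fixed positive degree $N'$, given by linear sections. Taking norms, we see that
$N(d) = NN'$ kills $A_0(X)$ for all fibers. We conclude by Theorem~\ref{thm:Main}.
$\hfill\square$

\begin{remk}\label{remk:p-part}
The hypothesis $\ell \neq p$ is used only in \S~\ref{sec:Char}, where it allows us to represent every character by a vertical divisor.
Wildly ramified characters of order $p$ have no such description, and the slope does not detect them. The vanishing of the $p$-primary
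part of $A_0(X)$ is therefore not decided by the arguments given here.
\end{remk}

\begin{thebibliography}{99}

\bibitem{BM} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.

\bibitem{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{CT05} J.-L. Colliot-Th\'el\`ene, \emph{Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique}, Invent. Math. \textbf{159} (2005), 589--606.

\bibitem{CT11} J.-L. Colliot-Th\'el\`ene, \emph{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in: Arithmetic geometry, Lecture Notes in Math. \textbf{2009}, Springer, 2011, 1--44.

\bibitem{ELW} H. Esnault, M. Levine and O. Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015), 693--718.

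\bibitem{EW} H. Esnault and O. Wittenberg, \emph{On the cycle class map for zero-cycles over local fields}, with an appendix by S. Bloch, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 483--520.

\bibitem{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{HW} W. Hu and P. Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

\bibitem{IHC} \emph{The integral Hodge conjecture for one-cycles on rationally connected varieties}, preprint, arXiv:2612.11775.

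\bibitem{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem{KollarBook} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Kollar99} J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. \textbf{150} (1999), 357--367.

\bibitem{Kollar04} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem{Miyaoka} Y. Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987), 245--268.

\bibitem{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem{SS} S. Saito and K. Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. \textbf{172} (2010), 1593--1639.

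\bibitem{Scholze} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem{Temkin} M. Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem{Tian} Z. Tian, \emph{Zero cycles on rationally connected varieties over Laurent fields}, preprint, 2020.

\bibitem{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem{Wu} P. Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\end{thebibliography}

\end{document}
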